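# Optimal Hamilton covers of spectral expanders and of the whole random graph process

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A *Hamilton cover* of a graph $G$ is a family of Hamilton cycles of $G$ that together contain every edge. It has at least $\lceil\Delta(G)/2\rceil$ members, and is *tight* if equality holds.

### Previous results

Hefetz, Kühn, Lapinskas and Osthus [6] proved that $G_{n,p}$ a.a.s. has a tight cover when $\log^{117}n/n\le p\le 1-n^{-1/8}$. Draganić, Glock, Munhá Correia and Sudakov [2] lowered the left endpoint to $C\log n/n$. The best known result is due to Draganić and Krivelevich [4], who cover the range
$$\frac{\log n+\log\log n+\omega(1)}{n}\le p\le 1-\frac{\omega(1)}{n^2},$$
and also the hitting time of minimum degree two. These theorems concern one density, or one time. Having a tight cover is not a monotone property, and [6] asks at which times the random graph process has it.

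The paper [6] also raises the problem for sparse pseudorandom graphs. For a $d$-regular multigraph $G$, let $\lambda(G)$ be the norm of its adjacency matrix on the orthogonal complement of the constant vectors. Kühn and Osthus [7] obtained Hamilton decompositions of regular robust expanders of linear degree. For sparse graphs, Draganić, Kim, Lee, Munhá Correia, Pavez-Signé and Sudakov [3] showed that $\lambda\le d/C(\varepsilon)$ gives a packing of $(1-\varepsilon)d/2$ Hamilton cycles and a cover by $(1+\varepsilon)d/2$. They conjectured that an exact decomposition exists when $d$ is even and $\lambda\le d/C$. Under the weaker assumption $\lambda\le(1-\gamma)d$, Bradač and Janzer [1] and Müyesser [10] found a single Hamilton cycle when $d$ is at least polylogarithmic.

### New results

Let $(G_t)$ be the random graph process on $n$ vertices, so that $G_t$ has $t$ edges.

**Theorem 1.** *A.a.s. the following holds simultaneously for all $1\le t\le\binom n2$. The graph $G_t$ has a tight Hamilton cover if and only if $\delta(G_t)\ge2$, with one exception: for odd $n$ there is no tight cover at $t=\binom n2-1$.*

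Theorem 1 implies the tight-cover theorems of [2, 4, 6], including the hitting-time theorem. Its main ingredient is a deterministic result.

**Theorem 2.** *There is $n_0$ such that the following holds for all $n\ge n_0$ and $0<\gamma\le1$. Let $G$ be a loopless $d$-regular multigraph on $n$ vertices, with edge multiplicities at most two, such that*
$$\lambda(G)\le(1-\gamma)d\qquad\text{and}\qquad d\ge(\gamma^{-1}\log n)^{50}.$$
*Then $G$ has $\lfloor d/2\rfloor$ edge-disjoint Hamilton cycles and a tight Hamilton cover. In particular, if $d$ is even then $G$ has a Hamilton decomposition.*

This proves the conjecture of [3] for $d\ge(2\log n)^{50}$ and large $n$, under a much weaker spectral assumption. We do not settle that conjecture for smaller degrees.

Below, $A$ denotes an adjacency matrix, $J$ an all-ones matrix, and $\|\cdot\|$ the operator norm. An *$f$-factor* is a spanning subgraph with degree function $f$.

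**Corollary 3.**

(a) *Let $G$ be a simple graph on $n\ge n_0$ vertices, and put $d=2\lceil\Delta(G)/2\rceil$. Suppose that $d\ge(\gamma^{-1}\log n)^{50}$ and that $\|A-pJ\|+d-\delta(G)\le(1-\gamma)d$ for some $p$. Then $G$ has a tight cover using each edge at most twice if and only if it has a $(d-d_G)$-factor.*

(b) *Fix $\varepsilon>0$ and let $np\ge\log^{51}n$. A.a.s. every $d$-regular spanning subgraph of $G_{n,p}$ with $d\ge(1/2+\varepsilon)np$ satisfies the conclusion of Theorem 2.*

*Proof.* (a) Given the factor, double its edges and apply Theorem 2. Conversely, the edges used twice form such a factor.

(b) By Chernoff's bound and (MB) below, every such subgraph has $\lambda\le\|A-pJ\|+\Delta(G_{n,p})-d\le(1/2-\varepsilon+o(1))np$. ∎

### Method and credit

To prove Theorem 2 we reserve switches shared by two future Hamilton cycles. Using a switch merges two cycles of one 2-factor and leaves the cycle structure of the other unchanged (Lemma 10). We then decompose all remaining edges exactly into path systems attached to these structures (Section 4). These two steps are the main new ingredients.

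Our chains are versions of the Hamilton routers of Bowtell, Montgomery, Müyesser and Pokrovskiy, with comparators in the style of Hyde, Morrison, Müyesser and Pavez-Signé; see [10]. Lemma 9 follows the strategy of [10]. So does the vertex sampling in Lemma 5, which is credited there to Ferber, Han, Mao and Vershynin. Closed ladders are a standard absorbing gadget. Layering along Walecki paths is used in [5], and regularising by factors in [6]. Section 6 adapts the forest scheme of [2, 4], and combines it with Pósa rotations and a union bound over sparse subgraphs, as in [9].

## 2. Tools

We use Chernoff bounds for bounded independent variables and for sampling without replacement. We also use their adapted form: if $0\le\xi_i\le b$ and the successive conditional expectations sum to at most $\mu$, then $\Pr(\sum\xi_i\ge2\mu)\le e^{-\mu/(3b)}$. We need four further results.

**(MC)** Matrix Chernoff [11, Theorem 2.2]. Let $\Sigma$ be the sum of a uniform sample, without replacement, from a family of positive semidefinite matrices of dimension at most $n$ and norm at most $b$. If $\|\mathbb E\Sigma\|\le\mu$ and $0<\eta\le1$, then $\Pr(\|\Sigma\|\ge(1+\eta)\mu)\le ne^{-\eta^2\mu/(3b)}$.

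**(MB)** A case of matrix Bernstein [12, Theorem 1.6]. Take a multigraph with at most $n$ vertices and maximum degree $\Delta$. Either keep each edge independently with probability $\theta$, or orient the edges independently and uniformly and put $\theta=1/2$. The resulting adjacency or biadjacency matrix $M$ satisfies $\Pr(\|M-\mathbb EM\|\ge x)\le2ne^{-x^2/(2\theta\Delta+x)}$.

**(F)** Max-flow min-cut. Let $B$ be a bipartite multigraph with sides $X,Y$. Write $f(I)=\sum_{v\in I}f(v)$, and call $f$ *balanced* if $f(X)=f(Y)$. For a balanced nonnegative integer function $f$, an $f$-factor exists if and only if $f(I)-f(I')\le e(I,Y\setminus I')$ for all $I\subseteq X$ and $I'\subseteq Y$.

**(LP)** Lang and Postle [8]. For large $\Delta$, every simple graph of maximum degree at most $\Delta$ decomposes into at most $\Delta/2+\sqrt\Delta(\log\Delta)^{O(1)}$ linear forests.

### Good graphs

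In Sections 2–4, graphs may have double edges, and
$$\ell=\lceil\gamma^{-1}\log n\rceil .$$
Asymptotic notation refers to $n\to\infty$, uniformly in $\gamma$. Note that $1/\ell=o(\gamma)$. An event is *very likely* if it fails with probability $n^{-\omega(1)}$.

Let $M$ be an $X\times Y$ matrix with entries in $\{0,1,2\}$, where $|X|,|Y|\le n$. Let $\sigma(M)$ be the maximum of $x^TMy$ over unit vectors $x,y$ orthogonal to the constants. Call $M$ *good with density $\rho$* if

- **(G1)** its row sums are $(1+O(1/\ell))\rho|Y|$ and its column sums are $(1+O(1/\ell))\rho|X|$;
- **(G2)** $\sigma(M)\le(1-\Omega(\gamma))\rho\sqrt{|X||Y|}$.

Its *degree* is $\rho\min(|X|,|Y|)$. A *good graph* has a good adjacency matrix. A *good pair* is a bipartite graph with a good biadjacency matrix.

In each lemma, the implicit constants in the conclusion depend only on those in the hypotheses. When we delete many subgraphs in succession, we apply Lemma 4 once to their union. Thus all constants remain absolute.

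The norm of a nonnegative matrix is at most the geometric mean of its largest row sum and its largest column sum. If (G1) holds, splitting off the constant vectors therefore gives
$$\sigma(M)\le\|M-\rho J\|\le\sigma(M)+O(1/\ell)\rho\sqrt{|X||Y|}\le(1+O(1/\ell))\rho\sqrt{|X||Y|}.\tag{1}$$
Also, $\sigma$ is a seminorm and does not increase on passing to a submatrix. These facts give the following lemma.

**Lemma 4 (stability).** *A good matrix stays good if we decrease entries, or delete an $O(1/\ell)$ fraction of its rows and columns, provided that each remaining row and column loses an $O(1/\ell)$ fraction of its sum. The edge-disjoint union of a good pair and a pair on the same sides satisfying (G1) with the same density is good, if its multiplicities are at most two.*

**Lemma 5 (sampling).** *Each of the following conclusions is very likely.*

(a) *If $M$ is good with density $\rho$ and $X'$ is a random set of $m$ rows, where $\rho m\ge\ell^4$, then $M[X',Y]$ is good with density $\rho$. The same holds for columns.*

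(b) *Let $H$ be a good graph with $N$ vertices and density $\rho$. Let $X',Y'$ be random disjoint $m$-sets, where $\rho m\ge\ell^4$ and $m=O(N/\ell)$. Then $H[X',Y']$ and $H[X'\cup Y']$ are good with density $\rho$.*

(c) *In a good graph or pair of density $\rho$ and degree $D$, keep each edge independently with probability $\theta\ge\ell^4/D$. The result is good with density $\theta\rho$. A random orientation of a good graph with $D\ge\ell^4$ has a good adjacency matrix, with density $\rho/2$.*

*Proof.* In each case (G1) follows from Chernoff's bound.

(a) Let $b_x$ be the rows of $M-\rho J$, viewed as column vectors. Then $\|b_x\|^2=O(\rho|Y|)$. By (1), the expectation of $\sum_{x\in X'}b_xb_x^T$ has norm at most $(1-\Omega(\gamma))\rho^2m|Y|$. Now (MC) with $\eta=1/\ell$ gives (G2), with failure probability $ne^{-\Omega(\rho m/\ell^2)}$.

(b) Sample the rows $X'$, delete the columns $X'$ using Lemma 4, and sample the columns $Y'$. This shows that $H[X',Y']$ is good. Now consider $A-\rho J$ on $X'\cup Y'$. By (1), its two off-diagonal blocks have norm at most $(1-\Omega(\gamma))\rho m$, and its two diagonal blocks have norm at most $(1+O(1/\ell))\rho m$. Its norm is therefore at most $(1-\Omega(\gamma))2\rho m$.

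(c) Apply (MB) with $x=\theta\rho\sqrt{|X||Y|}/\ell$. ∎

**Lemma 6 (factors).** *Let $B$ be a good pair and $0<\theta\le1/2$. If $f$ is a balanced integer function with $f=(1+O(1/\ell))\theta d_B$, then $B$ has an $f$-factor. In particular, a good pair with equal sides and degree at least two has a perfect matching.*

*Proof.* Put $b=f-\theta d_B$. For $I\subseteq X$ and $I'\subseteq Y$, put $e_1=e(I,Y\setminus I')$ and $e_2=e(X\setminus I,I')$. Then
$$f(I)-f(I')=\theta(e_1-e_2)+b(I)-b(I').$$
By (F), it suffices to prove $|b(I)-b(I')|\le\theta(e_1+e_2)$.

This inequality is unchanged when both sets are complemented. So we may assume $\alpha+\beta\le1$, where $\alpha=|I|/|X|$ and $\beta=|I'|/|Y|$. Put $E=\rho|X||Y|$ and $\tau=\alpha(1-\beta)+\beta(1-\alpha)$. Then $\tau\ge(\alpha+\beta)/2$ and $\sqrt{\alpha(1-\alpha)\beta(1-\beta)}\le\tau/2$. Applying (G2) to the centred indicator vectors gives
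$$e(I,I')\le E\big(\alpha\beta+(1-\Omega(\gamma))\tau/2+O(\tau/\ell)\big).$$
Hence $e_1+e_2=d_B(I)+d_B(I')-2e(I,I')=\Omega(\gamma\tau E)$, whereas $|b(I)-b(I')|=O(\theta\tau E/\ell)$. ∎

**Lemma 7 (exact splitting).** *Let $Q\ge2$, and let $B$ be a good pair or good graph of degree at least $Q^3\ell^4$. Let $a_1,\dots,a_Q$ be integer functions with $\sum_i a_i=d_B$ and $a_i=(1+O(1/\ell))d_B/Q$. Assume that each $a_i$ is balanced (for a pair) or has even sum (for a graph). Then $B$ decomposes into an $a_1$-factor, …, an $a_Q$-factor.*

*Proof.* First let $B$ be a pair. Partition its edges at random into $\binom Q2$ pairs $B_{ij}=B_{ji}$, with degree functions $d_{ij}$. By Lemma 5 we may assume that all are good. Put
$$b_i=a_i-\tfrac12\sum_{j\ne i}d_{ij},\qquad f_{ij}=\tfrac12d_{ij}+\frac{b_i-b_j}{Q}.$$
These functions are balanced, and $\sum_i b_i=0$. Consequently
$$\sum_{j\ne i}f_{ij}=a_i,\qquad f_{ij}+f_{ji}=d_{ij},\qquad f_{ij}=(1+O(1/\ell))d_{ij}/2 .$$

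For $i<j<Q$, round the values of $f_{ij}$ up or down so that it stays balanced, and reset $f_{ji}=d_{ij}-f_{ij}$. Then reset each $f_{iQ}$ so that $\sum_{j\ne i}f_{ij}=a_i$. Each value changes by at most $Q=O(d_{ij}/\ell)$.

For all $i<j$, Lemma 6 gives an $f_{ij}$-factor of $B_{ij}$. Put it in class $i$, and put the rest of $B_{ij}$ in class $j$. The classes $i<Q$ have the required degrees, and hence so does class $Q$.

Now let $B$ be a graph. Choose an orientation as in Lemma 5(c), with out- and in-degrees $d^\pm$. The array
$$\frac{a_i(v)}2+\frac{d^+(v)-d^-(v)}{2Q}$$
has integer line sums $d^+(v)$ and $a_i(V)/2$. By integrality of flows, its entries can be rounded up or down to integers $a_i^+(v)$ with the same line sums. Apply the bipartite case to the pair formed by the tails and heads of the arcs, with demands $a_i^+$ on tails and $a_i-a_i^+$ on heads. ∎

## 3. Switches shared by two Hamilton cycles

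Let $H$ be a good graph with $N$ vertices and degree $D$. A vertex set is *$j$-sparse* if every vertex sends $O(D/\ell^j)$ edges to it. Such a set has size $O(N/\ell^j)$.

**Lemma 8 (connecting).** *Suppose $D\ge\ell^{10}$. There is an integer $3\le h=O(\ell)$ with the following property. Let $Z$ be $j$-sparse, where $j\in\{3,4\}$. Let $(a_i,b_i)$ be pairs in $Z$, with each vertex occurring $O(1)$ times, and prescribe a length $2h$ or $2h+1$ for each pair. Then there are $a_i$–$b_i$ paths of these lengths (cycles when $a_i=b_i$) whose interiors are disjoint, avoid $Z$, and have a $(j-1)$-sparse union.*

*Proof.* Let $P$ be the transition matrix of the simple random walk on $H$. By (1), the normalised adjacency matrix is within $1-\Omega(\gamma)$ in norm of a rank-one matrix. So all nontrivial eigenvalues of $P$ have absolute value at most $1-\Omega(\gamma)$. Choose $h=O(\ell)$ such that $P^i(u,v)=(1+o(1))/N$ for all $i\ge h$.

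For every $i\ge1$ we have $P^i(u,v)\le3/D$ and $P^i(u,v)\le2P^i(v,u)$. Moreover, $P^i(u,Z')=O(\ell^{-j'})$ whenever $Z'$ is $j'$-sparse.

Consider a walk $w_0\dots w_t$ from $a$, conditioned to end at $b$, where $t\in\{2h,2h+1\}$. For $0<i<i'<t$,
$$\Pr(w_i=v)\le2P^i(a,v)+4P^{t-i}(b,v),\qquad\Pr(w_i=w_{i'})\le6/D.\tag{2}$$
The first bound holds because $i\ge h$ or $t-i\ge h$. For the second, put $s=i'-i$. The probability is at most $\max_vP^s(v,v)\cdot P^{t-s}(a,b)/P^t(a,b)$, and again $s\ge h$ or $t-s\ge h$.

Take one such walk for each prescribed pair, and fix a vertex $u$. By (2), the expected total number of edges from $u$ to their interiors is at most
$$O(1)\sum_vA_{uv}\sum_{i=1}^{2h}P^i(v,Z)\le\mu,\qquad\text{for some }\mu=\Theta(D/\ell^{j-1}).$$

Now choose the walks one at a time, stopping if some vertex sends more than $4\mu$ edges to the interiors chosen so far. Until we stop, the used set, including $Z$, is $(j-1)$-sparse. By (2), the next walk has distinct unused interior vertices with probability $1-O(\ell^{2-j})-O(\ell^2/D)\ge1/2$. Choose it conditioned on this event, which at most doubles expectations.

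Each walk contributes $O(\ell)$ edges at $u$. By the adapted Chernoff bound, it is very likely that no vertex ever exceeds $4\mu$. ∎

### Ladders and chains

A *switch* is an even cycle with vertices $v_i$, $i\in\mathbb Z_{2h}$. Its *rung $i$* is a path from $v_i$ to $v_{-i}$. Rungs are pairwise disjoint and have their interiors outside the switch. A *ladder* consists of one of the two perfect matchings of the switch, together with rungs. To *flip* it is to replace that matching by the other. We use two kinds of ladder.

- A *closed ladder* has rungs $1,\dots,h-1$. With either matching, it is a $v_0$–$v_h$ path through all of its vertices.
- An *open ladder* has rungs $2,\dots,h-1$. It consists of two paths, its *strands*. With one matching they join $v_0$ to $v_1$ and $v_{-1}$ to $v_h$. With the other they join $v_0$ to $v_{-1}$ and $v_1$ to $v_h$.

Both assertions follow by alternately following matching edges and rungs. Thus flipping a closed ladder in a 2-factor does not change the vertex sets of its cycles. Flipping an open ladder whose strands lie on different cycles merges those two cycles.

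Let $S,T$ be disjoint $m$-sets. A *linkage on* $U\supseteq S\cup T$ is a family of $m$ disjoint $S$–$T$ paths whose vertex sets partition $U$. A *chain* is a linkage $P_1,\dots,P_m$ together with $m-1$ disjoint open ladders, where the $i$th ladder has one strand in $P_i$ and the other in $P_{i+1}$.

**Merging observation.** *Take a chain on $U$ and a linkage on $S\cup W\cup T$, where $W\cap U=\emptyset$. Flipping some of the chain's open ladders turns their union into one cycle on $U\cup W$.*

Indeed, the union is 2-regular and each of its cycles contains some $P_i$. For $i=1,\dots,m-1$ in turn, flip ladder $i$ if its strands currently lie on different cycles. Cycles only merge, and after step $i$ the original sets $V(P_i)$ and $V(P_{i+1})$ lie on the same cycle.

**Lemma 9.** *In a good graph $H$ of degree $D\ge\ell^{10}$, any two distinct vertices $a,b$ are joined by a Hamilton path.*

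*Proof.* Put $m=\lfloor N/\ell^4\rfloor$, and choose random disjoint $m$-sets $S,T,R$. With probability $1-o(1)$ they avoid $a$ and $b$, they are 4-sparse, and the matrices $A[S,V(H)]$ and $A[T,V(H)]$ are good.

Apply Lemma 8 with $j=4$ to obtain disjoint switches through $m-1$ vertices of $R$, avoiding $S\cup T\cup\{a,b\}$. Apply it again with $j=3$ to add the rungs and connecting paths of a chain, with $P_1$ passing through an artificial edge $ab$. The vertex set of the chain is 2-sparse. The second application uses at least $m$ paths, each with two possible lengths. We can therefore arrange that the set $W$ of unused vertices has size divisible by $m$.

By Lemma 4, $H[W]$, $H[S,W]$ and $H[T,W]$ are good. Partition $W$ randomly into $m$-sets $W_1,\dots,W_s$. By Lemmas 5 and 6, very likely any two consecutive sets in $S,W_1,\dots,W_s,T$ are joined by a perfect matching. These matchings form a linkage. Apply the merging observation and delete the artificial edge. ∎

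**Lemma 10 (double routers).** *Let $H$ be a good graph on $U$ of degree at least $\ell^{11}$, and let $S,T\subseteq U$ be disjoint 4-sparse $m$-sets. Then $H$ has a subgraph $R$, with degree two on $S\cup T$ and degree four on the rest of $U$, with the following property.*

*If $W\cap U=\emptyset$ and $F_1,F_2$ are linkages on $S\cup W\cup T$, edge-disjoint from each other and from $R$, then $R\cup F_1\cup F_2$ decomposes into two Hamilton cycles on $U\cup W$.*

We call $R$ a *double router*.

*Proof.* Choose $2m+2$ random vertices outside $S\cup T$. Very likely they form a 4-sparse set. Name four of them $a_1,b_1,a_2,b_2$. By Lemma 8, find disjoint switches through the other $2(m-1)$, avoiding $S$, $T$ and the four named vertices. In each switch, colour one perfect matching red and the other blue. Divide the switches into two families $\mathcal C_1,\mathcal C_2$ of size $m-1$.

A second application of Lemma 8 supplies red and blue paths, all with disjoint new interiors, that form the following structures.

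- In red, the switches of $\mathcal C_1$ become the open ladders of a chain. Those of $\mathcal C_2$ become closed ladders lying along the paths of this chain. One path also contains an artificial edge $a_1b_1$.
- In blue, the same holds with $\mathcal C_1$ and $\mathcal C_2$ interchanged, and with artificial edge $a_2b_2$.

The used vertices form a 2-sparse set. Delete from $H$ all used edges, and all vertices of the red chain except $a_1,b_1$. The remainder is good by Lemma 4. By Lemma 9, we can replace $a_1b_1$ by a Hamilton path of the remainder. Do the same for blue, also avoiding the new red edges. We now have two edge-disjoint chains on $U$. Let $R$ be their union.

Given $F_1$ and $F_2$, colour them red and blue respectively. Exchanging the colours on a switch flips both of its ladders, and preserves the partition of the edges into two 2-factors.

By the merging observation, exchanges in $\mathcal C_1$ make the red factor a Hamilton cycle. In blue they flip only closed ladders, so the blue chain remains a chain. Exchanges in $\mathcal C_2$ then make the blue factor a Hamilton cycle. In red they flip only closed ladders, so the red factor remains a Hamilton cycle. ∎

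## 4. Proof of Theorem 2

**Lemma 11 (decomposition into linkages).** *Let $S,T,W$ be disjoint sets with $|S|=|T|=m$ and $|W|=\Theta(\ell^7m)$. Let $r\ge\ell^{40}$ and $r_0=\lfloor r/\ell\rfloor$. Suppose that a graph $H$ on $S\cup W\cup T$ satisfies the following.*

1. *The degrees are $r$ on $S\cup T$ and $2r$ on $W$.*
2. *The sets $S$ and $T$ are independent, and $H[S,T]$ is $r_0$-regular.*
3. *The pairs $H[S,W]$ and $H[T,W]$ are good.*
4. *Each $v\in W$ sends the same number $t(v)$ of edges to $S$ as to $T$.*

*Then $H$ decomposes into $r$ linkages on $S\cup W\cup T$.*

*Proof.* All degrees in $H[W]$ are even. Give it an Eulerian orientation, so that $v$ has in- and out-degree $r-t(v)$. Direct the other edges out of $S$ and into $T$. Note that $t(v)=\Theta(r/\ell^7)$ and $\sum_vt(v)=(r-r_0)m$.

Put $K=2\ell^9$, and write $r=r_1+\dots+r_K$ with the summands as equal as possible. We will split the arcs into $K$ acyclic classes, where class $c$ has out-degree $r_c$ on $S\cup W$ and in-degree $r_c$ on $W\cup T$. This suffices. By König's theorem, class $c$ splits into $r_c$ perfect matchings between tails $S\cup W$ and heads $W\cup T$. Each of these is a linkage because it is acyclic.

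*Arcs inside $W$.* By Walecki's theorem, the complete graph on $[K]$ decomposes into $K/2$ Hamilton paths. Taking both directions of each gives directed paths $\Pi_1,\dots,\Pi_K$. Every ordered pair of distinct labels is an arc of exactly one of them. Every label is first in exactly one and last in exactly one.

Label the vertices of $W$ independently and uniformly from $[K]$. An arc with distinct labels $i,j$ goes to the class $c$ with $ij\in\Pi_c$. For arcs with equal labels, fix a linear order on $W$. Put each increasing arc in a random class $c\le K/2$, and each decreasing arc in a random class $c>K/2$. Every class is acyclic, and remains so when arcs meeting $S\cup T$ are added.

Let $a_c^-(v)$ and $a_c^+(v)$ be $r_c$ minus the present in-degree and out-degree, respectively, of $v$ in class $c$. Then $\sum_ca_c^\pm(v)=t(v)$. Since $r/K^3\ge\ell^{12}$, Chernoff's bound lets us assume the following. Each label is used $O(|W|/K)$ times, each vertex of $S\cup T$ has $O(r/K)$ edges to each label, and
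$$a_c^-(v)=\begin{cases}r/K+O(r/K^2)&\text{if the label of $v$ is first in }\Pi_c,\\ t(v)/K+O(r/K^2)&\text{otherwise.}\end{cases}\tag{3}$$
The same holds for $a_c^+$, with "last" in place of "first".

*Arcs from $S$ to $T$.* Put
$$z_c=r_cm-\sum_va_c^-(v)=r_cm-\sum_va_c^+(v).$$
Then $\sum_cz_c=r_0m$, and by (3),
$$z_c=r_0m/K+O(r|W|/K^2)=(1+o(1))r_0m/K.$$
Decompose $H[S,T]$ into perfect matchings and list its edges one matching after another. Give the classes consecutive intervals of this list, of lengths $z_1,\dots,z_K$. Each class receives $O(r/(K\ell))$ edges at each vertex.

*Arcs from $S$ to $W$.* For each $v\in W$, let $c$ be the class in which its label is first. Give that class a random set of $a_c^-(v)-\lfloor t(v)/K\rfloor$ of the arcs from $S$ to $v$. This is an $O(\ell^{-2})$ fraction of those arcs. Very likely each class receives $O(r/(K\ell))$ such arcs at each vertex of $S$.

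The unassigned part $B$ of $H[S,W]$ is good by Lemma 4. Its degree is $\Omega(\ell^{33})$, which exceeds $K^3\ell^4$. The remaining demands of the classes sum to $d_B$. Each is $(1+O(1/\ell))d_B/K$, and each is balanced by the definition of $z_c$. So Lemma 7 completes the assignment.

The arcs from $W$ to $T$ are treated symmetrically. ∎

**Proof of Theorem 2.** The graph $G$ is good, so it has a Hamilton cycle by Lemma 9. If $d$ is odd, then $n$ is even, and we delete a perfect matching contained in this cycle. That one cycle covers the deleted edges. If the degree is now $2\bmod4$, delete a Hamilton cycle, again using Lemma 9. It therefore suffices to find a Hamilton decomposition of a good $d$-regular graph $G$ on a vertex set $V$, where $4\mid d$ and $d\ge\ell^{49}$.

Put
$$\rho=d/n,\qquad q=\ell^7,\qquad m=\lfloor n/\ell^7\rfloor .$$
Write $d/2=k_1+\dots+k_q$, where each $k_g=d/(2q)+O(1)$ is even. Group $g$ will supply $k_g$ Hamilton cycles. By Lemma 5, fix a set $Z$ of size $2\lfloor n/(2\ell)\rfloor$ such that $G[Z]$ and $A[Z,V]$ are good. Every vertex sends $O(d/\ell)$ edges to $Z$.

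**Step 1: routers and terminal edges.** For $g=1,\dots,q$ in turn, choose a fresh random set $U_g\subseteq Z$ of size $2\lfloor n/(2\ell^3)\rfloor$, and random disjoint $m$-sets $S_g,T_g\subseteq U_g$. Put $W_g=V\setminus U_g$. Very likely no vertex lies in more than $2q/\ell^2$ of the sets $U_g$. We abort if this, or any of the very likely events below, fails.

Stage $g$ will use $2k_g$ edges at each vertex of $U_g$, and $O(k_g/\ell^7)$ edges at each other vertex. So the used edges always form a graph of maximum degree $O(d/\ell^2)$.

Let $G'$ be the graph of edges unused before stage $g$. By Lemma 4, $G'[Z]$ and $A_{G'}[Z,V]$ are good, with constants independent of $g$. By Lemmas 5 and 4, very likely
$$G'[U_g],\qquad G'[S_g,T_g],\qquad G'[S_g,W_g],\qquad G'[T_g,W_g]$$
are good with density $\rho$, and $S_g,T_g$ are 4-sparse in $G'[U_g]$. For the last two pairs, sample rows of $A_{G'}[Z,V]$ and then delete the columns $U_g$.

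Write $r=k_g$ and $r_0=\lfloor r/\ell\rfloor$. We select three sets of edges.

(i) Take an $r_0$-factor of $G'[S_g,T_g]$. Lemma 6 applies with $\theta=r_0/(\rho m)=\Theta(1/\ell)$.

(ii) Choose $t_g:W_g\to\mathbb Z$ with sum $(r-r_0)m$ and with values differing by at most one. We take a good spanning subgraph of $G'[S_g,W_g]$ with degrees $r-r_0$ on $S_g$ and $t_g$ on $W_g$.

To find it, first keep each edge with probability $\theta=r/(2d)$. Very likely this gives a good pair whose degrees are $(1/2+O(1/\ell))$ times the targets. The edges not kept also form a good pair. Lemma 6, with the same $\theta$, supplies the missing degrees from them. The union is good by Lemma 4. Do the same for $T_g$, using the same function $t_g$.

(iii) Take $r/2$ edge-disjoint double routers in $G'[U_g]$ with terminal sets $S_g,T_g$, avoiding the edges from (i). At most $3r=O(d/\ell^7)$ edges are deleted at any vertex of this graph, whose degree is $\Theta(d/\ell^3)$. So Lemmas 4 and 10 apply each time.

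Stage $g$ uses exactly $2k_g$ edges at each vertex of $U_g$, and exactly $2t_g(v)$ edges at each $v\in W_g$, as promised.

**Step 2: distributing all other edges.** Let $\Gamma$ be the graph of edges still unused. Define
$$a_g=2k_g-2t_g\ \text{ on }W_g,\qquad a_g=0\ \text{ on }U_g .$$
Then $\sum_ga_g=d_\Gamma$. We decompose $\Gamma$ into $a_g$-factors.

First give each edge of $\Gamma[Z]$ to a random group $g$ for which both of its ends lie in $W_g$. There are at least $q/2$ choices. Very likely each group receives $O(d/(q\ell))$ edges at each vertex, so no demand is exceeded.

Next, each $v\in Z$ distributes its edges to $V\setminus Z$ among the groups, uniformly at random subject to meeting its remaining demands exactly. These choices are independent for different $v$. A given edge goes to a given group with probability $O(1/q)$. So very likely each group receives $O(d/(q\ell))$ edges at each vertex outside $Z$.

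The remaining demands vanish on $Z$ and equal $(1+O(1/\ell))d/q$ elsewhere. For each group their sum is even, because $a_g(V)$ is even and each assigned edge reduces the sum by two. The graph $\Gamma[V\setminus Z]$ is good by Lemma 4, and its degree exceeds $q^3\ell^4$. Lemma 7 completes the decomposition.

**Step 3: forming the cycles.** For each $g$, the $a_g$-factor together with the edges from (i) and (ii) satisfies the hypotheses of Lemma 11, with $r=k_g$. It therefore decomposes into $k_g$ linkages on $S_g\cup W_g\cup T_g$. Give two of these to each double router of group $g$. By Lemma 10 we obtain $k_g$ Hamilton cycles. Over all groups, every edge of $G$ is used exactly once. ∎

## 5. The process above polylogarithmic degree

From now on graphs are simple and $L=\log n$. We first prove Theorem 1 for $t\ge nL^{51}/4$.

Put $p=t/\binom n2$ and $q=1-p$. The graph $G_{n,p}$ has exactly $t$ edges with probability at least $n^{-2}$. Hence statements that fail in $G_{n,p}$ with probability $O(n^{-5})$ hold a.a.s. for all these $G_t$ simultaneously.

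Write $G=G_t$, $\mu=\sqrt{npL}$ and $f=2\lceil\Delta(G)/2\rceil-d_G$. The sum of $f$ is even. By (MB) and Chernoff's bound, we may assume that $\|A-pJ\|=O(\mu)$ and that all degrees are $np+O(\sqrt{npqL}+L)$. By Corollary 3(a) with $\gamma=1/2$, it suffices to find an $f$-factor.

**Case 1: $nq\ge L^{10}$.** Put $w=\sqrt{npq}$ and $Y=\{v:d_G(v)\le(n-1)p-w\}$. Since $G_t$ has average degree $(n-1)p$, we have $f\ge w$ on $Y$. Everywhere, $f=O(w\sqrt L)$.

We may assume that every vertex has at least $np/11$ neighbours in $Y$. To see this in $G_{n,p}$, expose the neighbourhood of a vertex and divide it into blocks of size $\lceil L^2\rceil=o(w)$, discarding a remainder. For one block, expose its internal edges. Its vertices then belong to $Y$ independently, each with probability at least $0.15$ by the central limit theorem. So at least a tenth of them do, except with probability $e^{-\Omega(L^2)}$. Take a union bound over vertices and blocks.

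By (MB) and Chernoff's bound, $G$ has an orientation with $\|\vec A-\frac p2J\|=O(\mu)$ in which every vertex has at least $np/30$ out-neighbours and at least $np/30$ in-neighbours in $Y$. Write $f=f^++f^-$, where $f^\pm$ are integer functions with equal sums and $|f^+-f^-|\le1$. We seek a subdigraph with out-degrees $f^+$ and in-degrees $f^-$.

If there is none, (F) gives sets $I,I'$ with
$$\vec e(I,I')<f^+(I)-f^-(V\setminus I')=f^-(I')-f^+(V\setminus I).$$
By symmetry, assume $0<|I|\le|I'|$. The inequality gives $\vec e(I,I')=O(\mu|I|)$. It also gives $|Y'|=O(\sqrt L\,|I|)$, where $Y'=Y\setminus I'$. The spectral bound yields $p|I||I'|=O(\mu|I'|)$, so $p|I|=O(\mu)$. Therefore
$$\frac{np}{30}|I|\le\vec e(I,I')+\vec e(I,Y')\le O(\mu|I|)+p|I||Y'|+O\big(\mu\sqrt{|I||Y'|}\big)=O(\mu\sqrt L\,|I|).$$
This contradicts $np\ge L^{51}/2$.

**Case 2: $nq<L^{10}$.** Both $f$ and the degrees of the complement $\overline G$ are $O(L^{10})$.

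We claim that an $f$-factor exists whenever $f(V)\ge n^{1/3}$. Take a subgraph $M\subseteq G$ with $d_M\le f$ and with as many edges as possible. The deficient vertices form a clique in $\overline G\cup M$, so $2e(M)\ge f(V)-O(L^{20})$.

If $M$ is not an $f$-factor, parity gives deficient vertices $u,v$, where $u=v$ is allowed if its deficiency is at least two. Only $O(L^{20})$ edges of $M$ meet their closed neighbourhoods in $\overline G\cup M$. Take any other edge $xy$ of $M$ and replace it by $ux$ and $vy$. This contradicts maximality, and proves the claim.

Let $\bar t=\binom n2-t$. Note that $f\ge d_{\overline G}-\delta(\overline G)$. There are three ranges.

- Suppose $\bar t\ge n/2$. In $G_{n,p}$, fix $\lceil\sqrt n\rceil$ vertices and expose the edges among them. Their degrees are then independent, and each takes any given value with probability at most $1/2$. By Chernoff's bound and a union bound over values, we may assume that at least $n^{1/3}$ vertices have degree different from $\Delta(G)$. The claim applies.
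- Suppose $n^{1/3}\le\bar t<n/2$. Then $\delta(\overline G)=0$, so $f(V)\ge2\bar t$ and the claim applies.
- Suppose $\bar t<n^{1/3}$. A.a.s. the last $\lfloor n^{1/3}\rfloor$ edges of the process form a matching, so $\overline G$ is a matching $a_1b_1,\dots,a_{\bar t}b_{\bar t}$. For even $n$ we have $f\ge1$, and the claim applies. For odd $n$, the function $f$ is the indicator of the matched vertices. If $\bar t\ge2$, the edges $b_ia_{i+1}$, with cyclic indices, form an $f$-factor. If $\bar t=0$, the empty graph does.

It remains to consider odd $n$ and $\bar t=1$. As observed in [6], there is then no tight cover. Every edge meets a vertex of degree $n-1$, so a cover by $(n-1)/2$ cycles would use every edge exactly once. This is impossible because two vertices have odd degree.

## 6. The sparse part of the process

Give the edges of $K_n$ independent uniform labels in $[0,1]$, and let $G(p)$ consist of those with label at most $p$. This realises the process. A.a.s. $G(L/n)$ has a vertex of degree less than two, and $G(L^{51}/n)$ has more than $nL^{51}/4$ edges.

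Fix an integer $d$ with $\lfloor L\rfloor\le d\le L^{51}$, and put $G^-=G(d/n)$ and $G^+=G((d+1)/n)$. Minimum degree two is clearly necessary for a cover. So a union bound over $d$ reduces Theorem 1 to the following statement.

**Proposition 12.** *With probability $1-n^{-\Omega(1)}$, every graph $G$ with $G^-\subseteq G\subseteq G^+$ and $\delta(G)\ge2$ has a tight Hamilton cover.*

### Extending linear forests

Put $D=\sqrt d\,L^{1/5}$. A vertex is *free* in a spanning linear forest $F$ if its degree in $F$ is at most one.

**Lemma 13.** *With probability $1-O(1/n)$, the following holds whenever $G^-\subseteq G\subseteq G^+$. Let $F$ be a spanning linear forest of $G$, and let $R$ be its set of isolated vertices. If every free vertex has at least $D$ neighbours in $R$, then $F$ lies in a Hamilton cycle of $G$.*

*Proof.* Put $b=\lceil L^{1/4}\rceil$ and $x_0=\lfloor Dn/(1000d)\rfloor$. Then $x_0^2d/n=\Theta(nL^{2/5})$.

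Call a path *admissible* if every component of $F$ is either a subpath of it or disjoint from it. For a graph $\Gamma\supseteq F$, a *booster* is a non-edge whose addition creates a Hamilton cycle containing $F$, or increases the maximum length of an admissible path. The following hold with probability $1-O(1/n)$.

(a) Every set $U$ spans at most $|U|(L^{1/5}+10d|U|/n)$ edges of $G^+$.

(b) Any two disjoint $x_0$-sets are joined by an edge of $G^-$.

(c) For all $F\subseteq\Gamma\subseteq G^+$ with $e(\Gamma)\le2bn$ and at least $x_0^2/2$ boosters, some booster lies in $G^-$.

For (a), put $y=L^{1/5}+10du/n$. The failure probability for sets of size $u$ is at most
$$\Big[\frac{en}{u}\Big(\frac{2du}{ny}\Big)^y\Big]^u\le\Big(\frac u{2n}\Big)^u,$$
since $2du/(ny)\le\min(1/5,du/n)$. These bounds sum to $O(1/n)$. For (b), use a union bound over at most $4^n$ pairs of sets. For (c), boosters are non-edges of $\Gamma$, so the failure probability is at most
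$$\sum_{j\le2bn}\binom{n^2}{j}\Big(\frac{2(d+1)}n\Big)^je^{-x_0^2d/(2n)}\le e^{O(bn\log d)-\Omega(nL^{2/5})}.$$

Assume (a)–(c), and fix $G$ and $F$. Let every free vertex choose $b$ distinct random edges of $G$ to $R$. We claim that, with positive probability,

$(*)$ every nonempty set $X$ of at most $x_0$ free vertices has more than $3|X|$ neighbours in $R$ along the chosen edges. Neighbours inside $X$ are counted.

Suppose that $|X|=x$ and that all its choices land in a set $Y$ of size $3x$. If $x\le n/d$, then $e_G(X\cup Y)\ge bx/2$ contradicts (a). If $n/d<x\le x_0$, then (a) gives
$$\sum_{v\in X}d_G(v,Y)\le2e_G(X\cup Y)\le xD/2 .$$
By the AM–GM inequality, the choices all land in $Y$ with probability at most $2^{-bx}$. There are at most $(ed)^{4x}$ pairs $(X,Y)$, so a union bound proves the claim.

By $(*)$, every component of $G[R]$ has more than $x_0$ vertices. So $G[R]$ is connected by (b). Let $\Gamma_0$ consist of $F$, the chosen edges, and a spanning tree of $G[R]$. The free vertices induce a connected subgraph of $\Gamma_0$.

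Let $\Gamma\supseteq\Gamma_0$ have no Hamilton cycle containing $F$, and let $P$ be a longest admissible path in $\Gamma$. Fix one end of $P$, and perform Pósa rotations using only pivots in $R$. These never delete an edge of $F$, so they preserve admissibility. Let $X$ be the set of other ends obtained. Its vertices are free, and by maximality all their neighbours in $R$ lie on $P$.

Each such neighbour $w$ is in $X$ or is next to a vertex of $X$ on $P$. Otherwise no edge of $P$ at $w$ is ever deleted, and a rotation at $w$ puts one of its neighbours on $P$ into $X$. Thus $X$ has at most $3|X|$ neighbours in $R$, and $(*)$ gives $|X|>x_0$. Now fix each of these ends in turn and rotate the other end. We obtain at least $x_0^2/2$ pairs that are the ends of an admissible path on $V(P)$.

Adding such a pair closes a cycle. If the cycle is spanning, it contains $F$. If not, some free vertex on it is adjacent to a free vertex off it. Open the cycle at the former by deleting an edge outside $F$, and append the $F$-component of the latter. This gives a longer admissible path. Hence all these pairs are non-edges of $\Gamma$ and are boosters.

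Starting from $\Gamma_0$, add boosters from $G^-$ using (c). At most $n$ additions are needed, so the number of edges stays below $2bn$. ∎

### Vertices of extreme degree

Let $\pi_j=e^{-d}d^j/j!$, and let $h$ be the largest integer with $\pi_h\ge n^{-0.9}$. Then $d\le h\le d+O(\sqrt{dL})$. Define
$$s=\sqrt d\,L^{1/3},\qquad S=\{v:d_{G^-}(v)\le d/1000\},\qquad X=S\cup\{v:d_{G^+}(v)\ge h-s\}.$$

**Lemma 14.** *With probability $1-n^{-\Omega(1)}$:*

(a) *$\Delta(G^-)\ge h$ and $\Delta(G^+)\le10d$;*

(b) *in $G^+$, distinct vertices of $X$ are at distance greater than $10$, and the ball of radius $5$ around each induces a tree;*

(c) *in $G^+$, every neighbour of a vertex of $S$ has degree at most $h/2$.*

*Proof.* Chernoff's bound gives the upper bound in (a). For $j\le10d$, a given vertex has degree $j$ in $G^\pm$ with probability $\Theta(\pi_j)$. This remains true if $O(1)$ other vertices are ignored.

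The number of vertices of degree $h$ in $G^-$ has mean $\Omega(n^{0.1})$. Conditioning on the edge between two vertices shows that their indicators have covariance $O(\pi_h^2d/n)$. Chebyshev's inequality completes (a).

Since $\pi_{j-1}/\pi_j=j/d$, every $j\ge h-2s$ satisfies
$$\pi_j\le n^{-0.9}e^{O(s\sqrt{L/d})}=n^{-0.9+o(1)}.$$
Also, Chernoff's bound shows that a degree is at most $d/1000$ with probability at most $e^{-0.99d}$. Now condition on all edge labels inside a vertex set of bounded size. By independence of the edges leaving it, any $i$ specified vertices of that set lie in $X$ with probability at most $n^{-0.9i+o(1)}$.

So the expected number of paths of length at most $10$ joining two vertices of $X$ is at most $n^{-0.8+o(1)}$. The expected number of connected unicyclic subgraphs on at most $11$ vertices that meet $X$ is at most $n^{-0.9+o(1)}$. This proves (b).

If $d\ge1.1L$, then $S$ is empty with the required probability. Otherwise Stirling's formula gives $h\ge2.5d$, because $1.1(2.5\log2.5-1.5)<0.9$. A degree exceeds $1.25d-1$ with probability at most $e^{-0.028d}$. Hence the expected number of edges violating (c) is $O(nd\,e^{-1.018d})=n^{-\Omega(1)}$. ∎

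### Proof of Proposition 12

Assume the conclusions of Lemmas 13 and 14. Fix $G$, and put $k=\lceil\Delta(G)/2\rceil\ge h/2$ and $W=X\cup N_G(S)$. We cover $G$ by $k$ linear forests to which Lemma 13 applies.

**Edges meeting $W$.** Define edge sets $E_1,\dots,E_k$ as follows.

- For $x\in X\setminus S$, partition the edges at $x$ among the $E_i$, with at most two in each.
- For $x\in S$, give each $E_i$ exactly two edges at $x$, so that every edge at $x$ is used. This is possible because $2\le d_G(x)\le2k$.
- For $u\in N_G(S)$, partition its edges not going to $S$ among the $E_i$, with at most one in each. This is possible by Lemma 14(c).

Let $V(E_i)$ be the set of vertices incident with $E_i$. Lemma 14(b) has the following consequences. Each $E_i$ is a linear forest, and every vertex has at most five neighbours in $V(E_i)$. A vertex outside $W$ lies in at most one $V(E_i)$, and has at most one neighbour in $\bigcup_iV(E_i)\setminus W$.

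**The other edges.** We have $\Delta(G-W)\le2k-s$. By (LP), $G-W$ decomposes into linear forests $F_1,\dots,F_{k'}$ with $k'\le k-s/3$.

Put $K=\lceil\sqrt d/L^{1/4}\rceil$. Then $K\to\infty$, $D=o(d/K)$ and $d/K=o(s)$. Colour the vertices independently and uniformly with residues modulo $K$, and let $R_i$ be the class of colour $i\bmod K$. We require that:

- every vertex outside $S$ has at least $d/(2000K)$ neighbours of each colour;
- for every $v$, there are at most $20d/K$ pairs $(i,w)$ with $vw\in F_i$ and $w\in R_i$.

The requirements at one vertex fail with probability at most $(K+1)e^{-\Omega(d/K)}$. They are independent of the requirements at all but $O(d^2)$ other vertices. By the Lovász local lemma, a suitable colouring exists.

Delete from each $F_i$ the edges meeting $R_i\cup V(E_i)$. At a vertex $v$, at most $2\lceil k/K\rceil$ edges are deleted because $v\in R_i$. At most $20d/K$ are deleted because the other end is in $R_i$, and at most three because of the sets $V(E_i)$. So the deleted edges form a graph of maximum degree $O(d/K)$.

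Distribute the deleted edges greedily into matchings $F_{k'+1},\dots,F_k$, where $F_i$ must avoid $R_i\cup V(E_i)$. For any edge, the number of forbidden indices is at most
$$2\lceil(k-k')/K\rceil+2+O(d/K)<k-k',$$
so this succeeds.

The $k$ graphs $E_i\cup F_i$, regarded as spanning subgraphs, are linear forests that cover $G$. In the $i$th forest, every vertex of $S$ has degree two, and every vertex of $R_i\setminus V(E_i)$ is isolated. So every free vertex has at least $d/(2000K)-5\ge D$ neighbours that are isolated in the forest. By Lemma 13, each forest extends to a Hamilton cycle of $G$.

This proves Proposition 12, and with it Theorem 1. ∎
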